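\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title[Kac polynomials and the Airy law]
{Kac polynomials of wild quivers, \\ the Airy law \\ and thermodynamic Bethe ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{center}{\bf Abstract}\end{center}
We determine the limit shape of the coefficients of Kac polynomials for every connected wild quiver, when the dimension vector grows in a direction interior to a Weyl chamber of the imaginary cone. The limit is always the Airy law, the law of the area under a Brownian excursion. This confirms, for these quiver varieties, an expectation of Hausel and Rodriguez Villegas. The proof rests on a subtraction-free Fermionic formula valid for arbitrary quivers. Its thermodynamic Bethe ansatz also gives the scale of the limit law and the asymptotics of the value at $q=1$.

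\section{Background and main results}

\subsection{Kac polynomials}

Let $\Gamma$ be a finite connected quiver on the vertex set $[1,r]$, with loops and multiple arrows allowed. For $v\in\Z_{\ge0}^r$, the number of isomorphism classes of absolutely indecomposable representations of dimension $v$ over $\mathbb F_q$ is a polynomial \cite{Kac}
\[
A_v(q)=\sum_{k\ge0}A_{v,k}\,q^k .
\]
Its coefficients are nonnegative integers \cite{HLV}. For indivisible $v$ they are the Betti numbers of a smooth quiver variety, and $k$ measures the distance from the middle degree \cite{CV,HLV}. For one vertex with two loops the first polynomials are
\[
A_1=q^2,\qquad A_2=q^5+q^3,\qquad A_3=q^{10}+q^8+q^7+q^6+q^5+q^4 .
\]
When $A_v\ne0$, let $X_v$ be the random variable with $\mathrm{Prob}(X_v=k)=A_{v,k}/A_v(1)$. Two questions arise.
\begin{enumerate}
\item[(i)] Does $X_v$ have a limit law as $v$ grows, and on what scale?
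\item[(ii)] How fast does the total Betti number $A_v(1)$ grow?
\end{enumerate}

\subsection{Large quiver varieties}

Question (i) comes from Hausel and Rodriguez Villegas \cite{HRV}. They found the Airy law for the toric quiver varieties of growing complete graphs. They also gave a saddle point heuristic for the quiver with one vertex and several loops, and suggested that the same law is universal for large quiver varieties.

The Airy law is known for noncommutative Hilbert schemes \cite{Re}, and saddle point methods explain its appearance for connected graphs \cite{FSS}. The value $A_v(1)$ has been studied by Lagrange inversion \cite{RV}, and the regime of fixed $v$ and many arrows in \cite{HeV,He}. To our knowledge no limit law for $X_v$ has been proved for a fixed wild quiver.

One obstacle is that $A_v$ is known through the logarithm of Hua's series \cite{Hua}. At a vertex without loops, its expansion involves massive cancellations.

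\subsection{Fermionic ensemble and main result}

Let $B_{ab}$ be the number of edges between $a$ and $b$, a loop being counted twice, and let $C_{ab}=2\delta_{ab}-B_{ab}$. The cone
\[
\mathcal C=\{\nu\in\R_{>0}^r\mid (C\nu)_a<0\ \text{ for all }a\}
\]
is nonempty exactly when $\Gamma$ is wild. Its Weyl group translates are dense in the cone of imaginary roots. Since $A_v$ is Weyl invariant \cite{Kac}, results for $\mathcal C$ carry over to all these translates.

Put $|v|=\sum_av_a$, and let $\mathcal A$ be the area under the normalized Brownian excursion. Our answer to (i) is
\begin{equation}\label{main}
\frac{X_v}{\sqrt{V|v|^3}}\longrightarrow\mathcal A
\qquad\text{as }\ |v|\to\infty,\quad \frac{v}{|v|}\to\nu\in\mathcal C,
\end{equation}
in distribution and with all moments. Our answer to (ii), along the ray through $\nu$, is
\[
A_v(1)\sim \mathrm{const}\cdot|v|^{-(r+4)/2}e^{\beta\cdot v}.
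\]
The quantities $V>0$ and $\beta\in\R^r_{>0}$ are defined by a variational problem in Section \ref{sec:tba}. The precise statement is Theorem \ref{th:main}.

The method comes from the work of Kuniba, Lyu and Okado on randomized box-ball systems \cite{KLO}. They read the summand of a Fermionic formula as a Gibbs weight on tuples of Young diagrams and find its equilibrium by the thermodynamic Bethe ansatz (TBA) \cite{YY}. Their limit shape solves a linear difference equation whose source term comes from the system size.

We apply this idea to a wild Cartan matrix. Here the strings create vacancies for one another, and an equilibrium exists with no source term. The limit shape is then a \emph{null vector} of the difference operator. This degeneracy produces a square root singularity, and from it the Airy law.

\subsection{Outline of the paper}

Section \ref{sec:ff} relates Kac polynomials to a Fermionic form with nonnegative terms. Section \ref{sec:tba} finds its equilibrium and proves concentration around it. Section \ref{sec:airy} states and proves the main theorem. Section \ref{sec:ex} gives examples, and Section \ref{sec:dis} lists what remains open. The letters $c,c'$ denote positive constants that may change from line to line.

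\section{Fermionic form}\label{sec:ff}

\subsection{Hua's formula}

We write $x=(a,i)$ and $x'=(b,j)$ for elements of $[1,r]\times\Z_{\ge1}$, and $\xi_x=\xi^{(a)}_i$ for the components of an array. We call $a$ the color and $i$ the length. Put
\[
K_{xx'}=C_{ab}\min(i,j),\qquad \bi_x=i,\qquad
v(\xi)_a=\sum_i i\,\xi^{(a)}_i,\qquad
\hat\xi^{(a)}_i=\sum_j\min(i,j)\,\xi^{(a)}_j .
\]
A \emph{configuration} is a finitely supported array $m$ of nonnegative integers. Equivalently, it is an $r$-tuple of Young diagrams with $m^{(a)}_i$ rows of length $i$ in the $a$-th one. There are $e^{O(\sqrt n)}$ configurations with $|v(m)|=n$.

Let $q=y^2=e^{\hbar}$, $(q)_m=\prod_{l=1}^m(1-q^l)$ and $\mathrm{Exp}\,f=\exp\sum_{d\ge1}f(T^d;y^d)/d$, where $T=(T_1,\dots,T_r)$. Hua's formula \cite{Hua} reads
\begin{equation}\label{hua}
H(T;q):=\sum_m\frac{q^{-m\cdot Km/2}\,T^{v(m)}}{\prod_x(q^{-1})_{m_x}}
=\mathrm{Exp}\sum_{v\ne0}\frac{A_v(q)}{q-1}T^v .
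\end{equation}
For $p\in\Z$ and $m\ge0$ set
\[
[p]=\frac{y^p-y^{-p}}{y-y^{-1}},\qquad \qb{p+m}{m}=\prod_{l=1}^m\frac{[p+l]}{[l]}.
\]
Given an integer $w\ge1$, define the \emph{vacancy} $p$ and the \emph{Fermionic form} $N_w$ by
\begin{equation}\label{Ndef}
p=w\bi-Km,\qquad N_w=\sum_mT^{v(m)}\prod_x\qb{p_x+m_x}{m_x}.
\end{equation}

\begin{proposition}\label{pr:exp}
$N_w=\mathrm{Exp}\sum_{v\ne0}\sum_kA_{v,k}\,[\,2k-1+w|v|\,]\,T^v$.
\end{proposition}
\begin{proof}
We use a factorization due to Mozgovoy \cite{Mo}. The $q$-binomial theorem gives
\begin{equation}\label{split}
\qb{p+m}{m}=\sum_{m'+m''=m}\frac{y^{p(m'-m'')}}{(q^{-1})_{m'}(q)_{m''}} .
\end{equation}
For $p=w\bi-K(m'+m'')$ we have
\[
p\cdot(m'-m'')=w|v(m')|-w|v(m'')|-m'\cdot Km'+m''\cdot Km''.
\]
Hence $N_w=H(y^wT;q)\,H(y^{-w}T;q^{-1})$. Now apply (\ref{hua}) to both factors.
\end{proof}

\subsection{Cancellation of negative vacancies}

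Call $m$ \emph{admissible} if $p_x\ge0$ for all $x$.

\begin{theorem}\label{th:mn}
For every quiver and every $w\ge1$, the sum in (\ref{Ndef}) may be restricted to admissible configurations.
\end{theorem}

For Dynkin quivers, statements of this kind were conjectured in \cite{HKOTY} and proved by Di Francesco and Kedem \cite{DK}. We follow their use of the quantum Q-system. The new point is that the case of an arbitrary quiver reduces to the following identity of rank one.

\begin{lemma}\label{le:a1}
Fix $j\ge1$, integers $p_j<0\le p_{j+1}$, and integers $d_i^\pm\ge0$ for $1\le i\le j$. For $m_1,\dots,m_j\ge0$ define $p_{j-1},\dots,p_0$ by
\begin{equation}\label{rec}
p_{i-1}=2p_i-p_{i+1}+2m_i-d_i^+-d_i^- .
\end{equation}
Then
\begin{equation}\label{van}
\sum_{m_1,\dots,m_j:\ p_0=0}\ \prod_{i=1}^j\qb{p_i+m_i}{m_i}y^{(d_i^--d_i^+)p_i/2}=0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $Q_0Q_1=yQ_1Q_0$. We work in the skew field of Laurent series in $Q_1^{-1}$, with coefficients in $\mathbb Q(y^{1/2})(Q_0)$ written on the left. Define $Q_{-1},Q_2,Q_3,\dots$ by
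\[
Q_{i+1}Q_{i-1}=y^{-1}Q_i^2-1\qquad(i\ge0).
\]
Then $Q_iQ_{i+1}=yQ_{i+1}Q_i$ and $Q_{i-1}Q_{i+1}=yQ_i^2-1$, and $Q_i$ has degree $i$ in $Q_1$. Put $M_i(k,l)=y^{-kl/2}Q_i^kQ_{i+1}^l$, so that
\[
M_i(k,l)M_i(k',l')=y^{(kl'-lk')/2}M_i(k+k',l+l').
\]

The element $Q_i^{-1}(y^{1/2}Q_{i+1}+y^{-1/2}Q_{i-1})$ equals $M_l(1,-1)+M_l(-1,1)-M_l(-1,-1)$ both for $l=i-1$ and for $l=i$. It is therefore independent of $i$. The resulting linear recursion shows that every $Q_i$ is a Laurent polynomial in $Q_{-1}$ and $Q_0$. Since $p_j<0\le p_{j+1}$, the same holds for
\[
Z=Q_1^{d_1^+}\cdots Q_j^{d_j^+}\,M_j(p_{j+1}+1,-p_j-1)\,Q_j^{d_j^-}\cdots Q_1^{d_1^-}.
\]
We have $Q_{-1}=(yQ_0^2-1)Q_1^{-1}$. So the coefficient of $Q_1^{-1}$ in $Z$ is a Laurent polynomial in $Q_0$ that vanishes at $Q_0=y^{-1/2}$.

We now compute this coefficient in another way. Apply the $q$-binomial theorem to $Q_{i+1}=M_{i-1}(-1,2)-M_{i-1}(-1,0)$. For all integers $p_i,p_{i+1}$ it gives the convergent expansion
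\begin{multline*}
Q_i^{d_i^+}M_i(p_{i+1}+1,-p_i-1)Q_i^{d_i^-}\\
=\sum_{m_i\ge0}\qb{p_i+m_i}{m_i}y^{(d_i^--d_i^+)(p_i+1)/2}M_{i-1}(p_i+1,-p_{i-1}-1),
\end{multline*}
with $p_{i-1}$ as in (\ref{rec}). Use this for $i=j,\dots,1$, and note that $M_0(p_1+1,-1)=(y^{1/2}Q_0)^{p_1+1}Q_1^{-1}$. At $Q_0=y^{-1/2}$, the coefficient of $Q_1^{-1}$ in $Z$ is then the left side of (\ref{van}) times a power of $y^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mn}]
Fix $v=v(m)$. As $w\ge1$, all vacancies of large length are positive. For a nonadmissible $m$, let $j$ be the largest length at which some vacancy is negative. The formula
\[
\hat m^{(a)}_i=v_a-\sum_{l>i}(l-i)m^{(a)}_l
\]
shows that the vacancies of length at least $j$ depend only on the rows longer than $j$. So we may fix $j$ and these rows, and sum freely over the shorter rows subject to $v(m)=v$.

Choose $a$ with $p^{(a)}_j<0$. The vertex $a$ has no loop, since otherwise all its vacancies are positive. Fix the rows of all colors $b\ne a$ as well. Then $p_i=p^{(a)}_i$ and $m_i=m^{(a)}_i$ satisfy (\ref{rec}) with
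\[
d_i^++d_i^-=d_i:=\sum_bB_{ab}m^{(b)}_i,
\]
and the condition $v(m)_a=v_a$ becomes $p_0=0$.

For $b\neq a$ we have $p^{(b)}_i=-B_{ab}p_i/2+\mathrm{const}$. By (\ref{split}), the product of the binomials of length $i$ and colors $b\ne a$ is a linear combination of the $y^{kp_i/2}$ with $k\in\{-d_i,-d_i+2,\dots,d_i\}$. The remaining sum is thus a linear combination of sums (\ref{van}), and it vanishes.
\end{proof}

\section{TBA analysis}\label{sec:tba}

From now on we fix $\nu\in\mathcal C$ with $|\nu|=1$.

\subsection{Entropy and TBA equation}

Suppose that $m\simeq n\rho$ with $n$ large. Then $p\simeq n\sigma$ with $\sigma=-K\rho$. As in \cite{KLO}, Stirling's formula leads to the entropy
\[
S(\rho)=\sum_x\mathfrak s(\rho_x,\sigma_x),\qquad
\mathfrak s(\rho,\sigma)=(\rho+\sigma)\log(\rho+\sigma)-\rho\log\rho-\sigma\log\sigma .
\]
We maximize it over $\mathcal P=\{\rho\mid\rho\ge0,\ \sigma\ge0,\ v(\rho)\le\nu\}$.

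\begin{proposition}\label{pr:tba}
The maximum is attained. A maximizer satisfies $\rho>0$, $\inf_x\sigma_x>0$ and $v(\rho)=\nu$. Moreover, there is $\beta\in\R^r_{>0}$ such that $u^*_x=1-e^{-\ell^*_x}:=\rho_x/(\rho_x+\sigma_x)$ obeys the TBA equation
\begin{equation}\label{tba}
u^*_x=\exp\bigl(-i\beta_a-(K\ell^*)_x\bigr).
\end{equation}
\end{proposition}
\begin{proof}
The set $\mathcal P$ is convex and compact in the product topology. On it $\sigma$ is bounded, so $\mathfrak s(\rho_x,\sigma_x)\le c\rho_x^{3/4}$. By H\"older's inequality the tails of $S$ are uniformly small. Hence $S$ is continuous and has a maximizer $\rho$.

\emph{Positivity.} The array $\rho^\circ_x=\nu_a2^{-i-1}$ lies in $\mathcal P$ and has $\sigma^\circ>0$. In particular $S(\rho)>0$. Suppose that exactly one of $\rho_x,\sigma_x$ vanishes. Passing to $(1-\epsilon)\rho+\epsilon\rho^\circ$ gains at least $c\epsilon\log(1/\epsilon)$ at $x$. By concavity it loses at most $\epsilon S(\rho)$ elsewhere. This is impossible, so $\rho$ and $\sigma$ have the same zeros. With $\sigma^{(a)}_0=0$ we have
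\[
2\sigma^{(a)}_i+2\rho^{(a)}_i=\sigma^{(a)}_{i-1}+\sigma^{(a)}_{i+1}+\sum_bB_{ab}\rho^{(b)}_i .
\]
A common zero would therefore spread to all $x$, contradicting $S(\rho)>0$.

\emph{No mass is lost.} Let $d=\nu-v(\rho)\ge0$ and $\sigma_\infty=\lim_i\sigma_i=-Cv(\rho)$. Suppose that $d_a>0$ and $\sigma^{(a)}_\infty>0$. Then $\inf_i\sigma_i^{(a)}>0$, and $\rho^{(a)}_j$ may be increased within $\mathcal P$. The rate of change of $S$ is at least
\[
\log\bigl(1+\sigma^{(a)}_j/\rho^{(a)}_j\bigr)-2\sum_ii\rho^{(a)}_i/\sigma^{(a)}_i ,
\]
which is positive for large $j$. This is impossible.

So $d_a>0$ implies $\sigma^{(a)}_\infty=0$, and then $(Cd)_a=(C\nu)_a<0$. If $d_a=0$, then $(Cd)_a\le0$ trivially. Adding the array $d_a2^{-i-1}$ to $\rho$ thus stays in $\mathcal P$ and decreases no $\sigma_x$. It would increase $S$ unless $d=0$. Hence $v(\rho)=\nu$ and $\sigma_\infty=-C\nu>0$, so that $\inf_x\sigma_x>0$.

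\emph{Equilibrium condition.} It follows that $\bi\cdot\ell^*<\infty$ and $\partial S/\partial\rho_x=-\log u^*_x-(K\ell^*)_x$. Finitely supported variations that preserve $v(\rho)$ show that this derivative has the form $i\beta_a$. Since $u^*_x\to0$ as $i\to\infty$ and $K\ell^*$ is bounded, $\beta_a>0$.
\end{proof}

We fix such a $\rho$, and put
\begin{equation}\label{Vdef}
V=\sum_x\rho_x\sigma_x(\rho_x+\sigma_x),\qquad T^*_a=e^{-\beta_a}.
\end{equation}
Choose $0<2\gamma<\min_a\beta_a$. Let $E_\gamma$ be the complex Hilbert space of arrays with $\sum_xe^{2\gamma i}|\xi_x|^2<\infty$. By (\ref{tba}), both $\rho$ and $\ell^*$ lie in $E_{2\gamma}\subset E_\gamma$. The operator $K$ maps $E_\gamma$ continuously into the bounded arrays.

\subsection{Difference equation for the equilibrium shape}

For a positive $\ell\in E_\gamma$ put $Y_x=(e^{\ell_x}-1)^{-1}$ and $D_\ell=\mathrm{diag}(Y)+K$. With $\hat\xi^{(a)}_0=0$ we have
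\begin{equation}\label{diff}
(D_\ell\xi)^{(a)}_i=Y^{(a)}_i\bigl(2\hat\xi^{(a)}_i-\hat\xi^{(a)}_{i-1}-\hat\xi^{(a)}_{i+1}\bigr)+\sum_bC_{ab}\hat\xi^{(b)}_i .
\end{equation}
This is the difference operator of \cite{KLO}. At $\ell=\ell^*$ we have $Y_x=\sigma_x/\rho_x$, and so $D_{\ell^*}\rho=0$.

\begin{lemma}\label{le:max}
Let $\phi\in E_\gamma$ be real and nonzero, with $\hat\phi\ge0$ and $D_\ell\phi\ge0$. Then $\inf_x\hat\phi_x>0$, and every element of $\ker D_\ell$ in $E_\gamma$ is a multiple of $\phi$.
\end{lemma}
\begin{proof}
By (\ref{diff}), a zero of $\hat\phi$ spreads to all neighboring indices, so $\hat\phi>0$. Suppose that $\hat\phi^{(a)}_i\to0$ as $i\to\infty$. The inequality $D_\ell\phi\ge0$ gives $-\phi^{(a)}_j\le2\hat\phi^{(a)}_j/Y^{(a)}_j$. Therefore
\[
\hat\phi^{(a)}_i=-\sum_{j>i}(j-i)\phi^{(a)}_j\le2\sum_{j>i}j\,\hat\phi^{(a)}_j/Y^{(a)}_j .
\]
Since $\sum_jj/Y^{(a)}_j<\infty$, this forces $\hat\phi^{(a)}_i=0$ for large $i$, a contradiction. The first claim follows.

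Let $\xi\in\ker D_\ell$ be real. Changing its sign if necessary, we have $\lambda=\sup_x\hat\xi_x/\hat\phi_x\in[0,\infty)$. The array $\psi=\lambda\phi-\xi$ satisfies $D_\ell\psi\ge0$ and $\inf_x\hat\psi_x=0$. By the first claim, $\psi=0$.
\end{proof}

In particular $\ker D_{\ell^*}$ is spanned by $\rho$. For $\rho'\in\mathcal P$ we have
\[
\mathfrak s(\rho'_x,\sigma'_x)\le-\rho'_x\log u^*_x+\sigma'_x\ell^*_x,
\]
with equality for all $x$ only if $D_{\ell^*}\rho'=0$. Summing over $x$ and using (\ref{tba}) gives $S(\rho')\le\beta\cdot v(\rho')$. Thus the maximizer is unique, and $S(\rho)=\beta\cdot\nu$.

\subsection{Limit shape of the Young diagrams}

For admissible $m$ define the weight
\[
\omega(m)=e^{-\beta\cdot v(m)}\prod_x\binom{p_x+m_x}{m_x},
\]
and put $\|\xi\|=\sum_xi|\xi_x|$.

\begin{proposition}\label{pr:lln}
The weight $\omega$ is bounded. For every $\delta>0$ there are $c,c'$ such that $\omega(m)\le c'e^{-cn}$ whenever $n=|v(m)|$ and $\|m/n-\rho\|\ge\delta$.
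\end{proposition}
\begin{proof}
By (\ref{tba}) and the symmetry of $K$,
\begin{equation}\label{prod}
\omega(m)=e^{w\bi\cdot\ell^*}\prod_x\binom{p_x+m_x}{m_x}(u^*_x)^{m_x}(1-u^*_x)^{p_x}.
\end{equation}
Each factor in the product is a binomial probability, so $\omega$ is bounded.

Consider a sequence with $n\to\infty$ and $\omega(m)\ge e^{-o(n)}$. We must show that $\|m/n-\rho\|\to0$. If $m_x\ge1$, then $p_x\le cn$, and the factor of index $x$ is at most $(u^*_x)^{m_x/2}(1-\sqrt{u^*_x})^{-p_x}$. As $u^*_x$ decays exponentially in $i$, for large $l$ we get
\[
\frac1n\sum_{x:\,i>l}i\,m_x\le c'e^{-cl}+o(1).
\]
So along a subsequence $m/n$ converges in norm to some $\rho'$ with $\|\rho'\|=1$, and $p_x/n\to\sigma'_x=-(K\rho')_x$.

Every factor in (\ref{prod}) is at least $e^{-o(n)}$. Hoeffding's inequality gives $\rho'_x=u^*_x(\rho'_x+\sigma'_x)$. Hence $\rho'\in E_\gamma$ and $D_{\ell^*}\rho'=0$, so $\rho'=\rho$.
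\end{proof}

\section{Airy law}\label{sec:airy}

\subsection{Main theorem}

\begin{theorem}\label{th:main}
Let $\Gamma$ be a connected wild quiver and let $\nu\in\mathcal C$ with $|\nu|=1$. Let $\beta$ and $V$ be as in Proposition \ref{pr:tba} and (\ref{Vdef}). Suppose that $n=|v|\to\infty$ and $v/n\to\nu$. Then $X_v/\sqrt{Vn^3}$ converges to $\mathcal A$ in distribution and with all moments. If moreover $v=n\nu+o(\sqrt n)$, then
\begin{equation}\label{growth}
A_v(1)\sim c(\nu)\,n^{-(r+4)/2}e^{\beta\cdot v}
\end{equation}
with a constant $c(\nu)>0$. For $r=1$ this constant is $(2\pi V)^{-1/2}$.
\end{theorem}

We expand the Fermionic form in $\hbar$. With $\lambda(z)=\log\frac{\sinh(z/2)}{z/2}=\frac{z^2}{24}+\cdots$, we have for all $p\in\Z$
\[
\qb{p+m}{m}=\binom{p+m}{m}\exp\sum_{l=1}^m\bigl(\lambda((p+l)\hbar)-\lambda(l\hbar)\bigr).
\]
In the exponent, the coefficient of $\hbar^{2k}$ is a polynomial in $(m,p)$ of degree $2k+1$ that is divisible by $m$. For $k=1$ it is $mp(m+p+1)/24$. Consequently $N_w=\sum_k\hbar^{2k}N_{w,k}$, where
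\begin{equation}\label{Nk}
N_{w,k}(T)=\sum_m\Pi_k(m)\,T^{v(m)}\prod_x\binom{p_x+m_x}{m_x}.
\end{equation}
Here $\Pi_k$ is a polynomial in the $m_x$ of degree at most $3k$. Its coefficients grow at most polynomially in the lengths involved, and its part of degree $3k$ takes the value $(V/24)^k/k!$ at $m=\rho$.

By Theorem \ref{th:mn}, the sum (\ref{Nk}) may be restricted to admissible $m$. By Proposition \ref{pr:lln}, it converges in the polydisc $\mathbb D=\{|T_a|<T^*_a\}$. We next study it near $T^*$, and then on the rest of the torus $|T_a|=T^*_a$.

\subsection{The singularity at the equilibrium point}

For $\ell\in E_\gamma$ and $t\in E_{2\gamma}$ define $G(\ell,t)\in E_\gamma$ by
\[
G(\ell,t)_x=1-e^{-\ell_x}-t_xe^{-(K\ell)_x}.
\]
The map $G$ is holomorphic, and $\partial_\ell G$ is the identity plus a trace class operator. Put $t(T)_x=T_a^i$ and $t^*=t(T^*)$. Then (\ref{tba}) says that $G(\ell^*,t^*)=0$. At a positive solution of $G=0$ we have $\partial_\ell G=\mathrm{diag}(u)D_\ell$, where $u=1-e^{-\ell}$.

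Let $\ell(t)$ be the solution of $G=0$ near $t=0$ with $\ell(0)=0$, and set
\[
\mathcal N_w(t)=\frac{e^{w\bi\cdot\ell(t)}}{\det\partial_\ell G(\ell(t),t)} .
\]
The equation $G=0$ reads $u_x=t_x\prod_{x'}(1-u_{x'})^{K_{xx'}}$. Apply Good's inversion formula \cite{Go} to $\prod_x(1-u_x)^{-wi-1}$, with finitely many $t_x$ nonzero. It shows that the coefficient of $t^m$ in $\mathcal N_w$ is $\prod_x\binom{p_x+m_x}{m_x}$; compare \cite{KNT}.

Write $\Pi_k(m)=\sum_J\pi_J\prod_xm_x(m_x-1)\cdots(m_x-J_x+1)$, where $J$ runs over multi-indices of total degree at most $3k$. Then for small $T$
\begin{equation}\label{op}
N_{w,k}(T)=\sum_J\pi_J\,t^J\partial^J\mathcal N_w\big|_{t=t(T)} .
\end{equation}
For $T$ near $\overline{\mathbb D}$, the $E_{2\gamma}$-norm of the single component $t(T)_x$ is exponentially small in $i$. By Cauchy's estimates, (\ref{op}) converges locally uniformly wherever $\mathcal N_w$ is holomorphic.

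\begin{lemma}\label{le:ray}
The solution $\ell(t)$ continues holomorphically along $t(e^{-s}T^*)$, $s>0$, with $\partial_\ell G$ invertible. On this ray $\hat\ell\le\hat\ell^*$, and $\ell\to\ell^*$ as $s\to0$.
\end{lemma}
\begin{proof}
Each $G_x$ is a concave function of $(\ell,s)$, and real solutions are positive. For two real solutions $(\ell,s)$ and $(\ell',s')$, concavity gives
\begin{equation}\label{conc}
D_\ell(\ell'-\ell)\ge(s-s')\,\bi ,
\end{equation}
with strict inequality at each $x$ where $\ell'_x\ne\ell_x$.

Let $\mathcal S$ be the set of real solutions with $s\ge0$ and $\hat\ell\le\hat\ell^*$. They satisfy $0<\ell_x\le ce^{-i\beta_a}$, so the projection of $\mathcal S$ to $s$ is proper. For $s>0$, apply (\ref{conc}) with $(\ell',s')=(\ell^*,0)$, and then Lemma \ref{le:max} with $\phi=\ell^*-\ell$. We obtain $\inf_x\hat\phi_x>0$ and $\ker D_\ell=0$. So $\partial_\ell G$ is invertible, and the local branch of solutions stays in $\mathcal S$.

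Thus $\mathcal S$ is a covering over $s>0$. For large $s$ it contains the small solution, which therefore continues to all $s>0$.

Let $\ell'$ be a limit point as $s\to0$. By (\ref{conc}), $D_{\ell^*}(\ell'-\ell^*)\ge0$. The scalar product of this array with $\rho$ vanishes, because $D_{\ell^*}$ is symmetric and kills $\rho$. So equality holds at every $x$, and $\ell'=\ell^*$.
\end{proof}

\begin{lemma}\label{le:fold}
There is a holomorphic function $\kappa(t)$ near $t^*$, real for real $t$ and vanishing at $t^*$, with the following properties. On the branch of Lemma \ref{le:ray}, $\ell$ and $\sqrt\kappa\,\mathcal N_w$ are holomorphic functions of $(t,\sqrt\kappa)$, and the latter is nonzero at $(t^*,0)$. At that point
\begin{equation}\label{dk}
t_x\frac{\partial\kappa}{\partial t_x}=-\rho_x,\qquad
\frac{\partial\ell}{\partial\sqrt\kappa}=-\sqrt{2/V}\,\rho .
\end{equation}
As a function of $\beta'=-\log T$, $\kappa(t(T))$ has gradient $\nu$ and negative definite Hessian at $\beta'=\beta$.
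\end{lemma}
\begin{proof}
At $(\ell^*,t^*)$ the operator $\partial_\ell G$ has index zero, and its kernel is spanned by $\rho$. Its range is the kernel of the functional $\xi\mapsto(\rho+\sigma)\cdot\xi$. Choose a real $e$ with $(\rho+\sigma)\cdot e=1$, and write $\ell=\ell^*+\zeta\rho+\chi$ with $\chi$ in a fixed complement of $\rho$.

The implicit function theorem solves $G(\ell,t)=g\,e$ for holomorphic $\chi(\zeta,t)$ and $g(\zeta,t)$. We have $g=(\rho+\sigma)\cdot G$. By Cramer's rule, $\det\partial_\ell G$ is $\partial_\zeta g$ times a nonvanishing function.

At the base point $\partial_\zeta g=0$, $\partial_\zeta\chi=0$ and $t_x\partial g/\partial t_x=-\rho_x$. Consider a real straight line through the base point in the variables $(\zeta,\beta')$, and denote derivatives along it by a dot. The term containing $\ddot\ell$ is killed by $\rho+\sigma$, so
\begin{equation}\label{second}
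\ddot g=-\sum_x\Bigl(\sigma_x\dot\ell_x^{\,2}+\rho_x\bigl(i\dot\beta'_a+(K\dot\ell)_x\bigr)^2\Bigr).
\end{equation}
This is negative unless $\dot\zeta$ and $\dot\beta'$ both vanish. In particular $\partial_\zeta^2g=-V$.

The Morse lemma with parameters gives $g=\kappa(t)-\frac V2\tilde\zeta^2$. Here $\kappa(t)$ is the critical value of $g(\cdot,t)$, and $\tilde\zeta$ is a new coordinate with $\partial_\zeta\tilde\zeta=1$ at the base point. The solutions of $G=0$ are given by $\tilde\zeta=\pm\sqrt{2\kappa/V}$. The condition $\hat\ell\le\hat\ell^*$ selects the minus sign. On this branch $\partial_\zeta g$ is $\sqrt\kappa$ times a nonvanishing function. This proves the claims up to (\ref{dk}), and the Hessian is negative definite by (\ref{second}).
\end{proof}

We now regard $\kappa$ as a function of $T$. Let $T^\circ$ be a real point near $T^*$ with $\kappa(T^\circ)=0$. Let $\nu^\circ$ be the gradient of $\kappa$ in $\beta'$ at that point, normalized by $|\nu^\circ|=1$. Put $T_a=zT^\circ_ae^{\ii\theta_a}$ with $\theta_r=0$. By Lemma \ref{le:fold}, for $(z,\theta)$ near $(1,0)$,
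\begin{equation}\label{ztheta}
\begin{gathered}
\kappa=\Bigl(1-\frac z{z(\theta)}\Bigr)\bigl(1+o(1)\bigr),\\
\log z(\theta)=-\ii\,\nu^\circ\!\cdot\theta+\tfrac12\,\theta\cdot\Sigma\theta+O(|\theta|^3),
\end{gathered}
\end{equation}
where $\Sigma$ is positive definite and depends continuously on $T^\circ$. In particular $\kappa$ has no zero in $\mathbb D$ near $T^*$.

Say that $f$ has \emph{order $\alpha$ and amplitude $f_0$} if, in $\mathbb D$ near $T^*$, it equals $\kappa^{-\alpha}h(T,\sqrt\kappa)$ with $h$ holomorphic and $h(T^*,0)=f_0$. Let $(\frac12)_j=\frac12\cdot\frac32\cdots(j-\frac12)$ and
\[
a_k=\frac{(\frac12)_{3k}}{12^k\,k!}.
\]

\begin{proposition}\label{pr:peak}
The function $N_{w,0}$ has order $\frac12$ and nonzero amplitude. The ratio $N_{w,k}/N_{w,0}$ has order $3k$ and amplitude $a_k(V/2)^k$.
\end{proposition}
\begin{proof}
By Lemma \ref{le:ray}, the identity (\ref{op}) persists up to $T^*$. By Lemma \ref{le:fold}, each derivative in $t$ raises the order by one, and $t_x\partial/\partial t_x$ acts on the amplitude as $-\rho_x\partial/\partial\kappa$. Only the part of $\Pi_k$ of degree $3k$ contributes to the amplitude. It multiplies that of $\mathcal N_w$ by $(\frac12)_{3k}(V/24)^k/k!$.
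\end{proof}

\subsection{Absence of other singularities}

\begin{proposition}\label{pr:off}
Each $N_{w,k}$ extends holomorphically to a neighborhood of every point $T\ne T^*$ of the torus $|T_a|=T^*_a$. The function $N_{w,0}$ vanishes neither there nor in $\mathbb D$.
\end{proposition}
\begin{proof}
Choose $a$ such that $\theta_a=\arg T_a\in(0,2\pi)$, and let $x_0=(a,1)$. Write $m=(z,m')$ with $z=m_{x_0}$, and put $n=|v(m')|$. Write $\rho/(1-\rho_{x_0})=(z_0,\rho')$ in the same way. For a small $\delta>0$, call $m$ \emph{central} if
\[
\|m'-n\rho'\|\le\delta n,\qquad |z-nz_0|\le\delta n .
\]
By Proposition \ref{pr:lln}, the noncentral admissible terms of (\ref{Nk}) form a series that converges near $T$. For central $m$ we have $z\ge cn$ and $p_x\ge cn$ for all $x$, because $\inf_x\sigma_x>0$.

Fix $m'$ with $n$ large, and consider the window of $z$ for which $m$ is central. The weight $\omega(z,m')$ extends holomorphically to the vertical strip over this window, enlarged by $1$. Apart from $e^{-\beta_az}$, it consists of at most $n$ linear factors and three Gamma functions, all with arguments of real part at least $cn$. Hence $\partial_z\log\omega$ is real and bounded on the window, and $\partial_z^2\log\omega=O(1/n)$ in the strip. This gives
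\[
|\omega(z,m')|\le\omega(\mathrm{Re}\,z,m')\,e^{c'(\mathrm{Im}\,z)^2/n}.
\]
By Proposition \ref{pr:lln}, $\omega$ is bounded on the window and is $O(e^{-cn})$ at its two ends.

Up to a phase, the sum of the terms of (\ref{Nk}) over the window is
\[
\oint\Pi_k(z,m')\,\omega(z,m')\,\frac{e^{\ii\theta_az}}{e^{2\pi\ii z}-1}\,dz .
\]
The contour is a rectangle whose vertical sides pass through half-integers at the ends of the window, and whose horizontal sides lie on $|\mathrm{Im}\,z|=\epsilon n$. On it the last factor is $O(e^{-\min(\theta_a,2\pi-\theta_a)|\mathrm{Im}\,z|})$, and $\Pi_k=O(n^{3k})$. For small $\epsilon$, all four sides contribute $O(e^{-cn})$.

This bound survives a small complex change of $T$. There are $e^{O(\sqrt n)}$ choices of $m'$ for each $n$. So the sum over $m'$ converges near $T$, which gives the extension.

By Proposition \ref{pr:exp}, $\log N_{w,0}$ has nonnegative coefficients. It therefore converges in $\mathbb D$, and $N_{w,0}$ has no zero there. For $0<s<1$, Proposition \ref{pr:peak} also gives
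\[
|N_{w,0}(sT)|\ge N_{w,0}(sT^*)^{-1}\ge c\sqrt{1-s}.
\]
A zero at $T$ would make the left side $O(1-s)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

Call $f$ \emph{regular} if it is holomorphic in $\mathbb D$ and near every point of the torus other than $T^*$. The next lemma combines singularity analysis \cite{FO} with Fourier inversion in the usual way.

\begin{lemma}\label{le:tr}
There are numbers $\Omega_v=e^{\beta\cdot v+o(n)}$, independent of $f$, with the following property. If $f$ is regular, of order $\alpha>0$ and amplitude $f_0$, then as $n=|v|\to\infty$ and $v/n\to\nu$,
\[
[T^v]f=\Bigl(\frac{f_0}{\Gamma(\alpha)}+o(1)\Bigr)n^{\alpha-1}\,\Omega_v .
\]
If $v=n\nu+o(\sqrt n)$, then $\Omega_v\sim c\,n^{-(r-1)/2}e^{\beta\cdot v}$, with $c=1$ for $r=1$.
\end{lemma}
\begin{proof}
Since the Hessian of $\kappa$ is definite, we can choose $T^\circ$ in (\ref{ztheta}) with $\nu^\circ=v/n$ and $|T^\circ-T^*|=O(|v/n-\nu|)$.

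For $\theta$ outside a small neighborhood of $0$, $f$ is holomorphic in a disc $|z|<1+\epsilon$. These $\theta$ contribute an exponentially small amount. For $\theta$ in that neighborhood, $f$ is holomorphic in such a disc slit along $z(\theta)[1,\infty)$. A Hankel contour gives, uniformly,
\[
[z^n]f=z(\theta)^{-n}n^{\alpha-1}\Bigl(\frac{f_0}{\Gamma(\alpha)}+O(|\theta|)+o(1)\Bigr).
\]
Multiply by $(T^\circ)^{-v}e^{-\ii\theta\cdot v}$ and average over $\theta$. By (\ref{ztheta}) this yields the claim with
\[
\Omega_v=(T^\circ)^{-v}\bigl((2\pi n)^{r-1}\det\Sigma\bigr)^{-1/2}.
\]
Finally $(T^\circ)^{-v}=\exp\bigl(\beta\cdot v+O(n|v/n-\nu|^2)\bigr)$, because $\nu$ is normal to $\{\kappa=0\}$ at $\beta$.
\end{proof}

We recall the moments of the Airy law from \cite{Ja}. Define $\mathsf c_0=-\frac12$ and
\[
\mathsf c_j=\frac{3j-4}4\,\mathsf c_{j-1}+\sum_{l=1}^{j-1}\mathsf c_l\mathsf c_{j-l}\qquad(j\ge1).
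\]
Then
\begin{equation}\label{mom}
\mathbb E\mathcal A^j=\frac{4\sqrt\pi\,2^{-j/2}j!}{\Gamma\bigl(\frac{3j-1}2\bigr)}\,\mathsf c_j ,
\end{equation}
and these moments are $O((cj)^{j/2})$.

\begin{lemma}\label{le:aibi}
The formal series $F(z)=\sum_ka_kz^{-3k-1/2}$ satisfies
\[
-F'/F=4\sum_{k\ge0}\mathsf c_{2k+1}z^{-3k-1}.
\]
\end{lemma}
\begin{proof}
The recursion for $\mathsf c_j$ says that both series $f_\pm=-2\sum_j\mathsf c_j(\pm\sqrt z)^{1-3j}$ solve $f'+f^2=z$. Their sum $\varphi=-4\sum_k\mathsf c_{2k+1}z^{-3k-1}$ and their difference $\psi$ satisfy
\[
\psi'=-\varphi\psi,\qquad 2\varphi'+\varphi^2+\psi^2=4z .
\]
Eliminating $\psi$ gives $\varphi''+3\varphi\varphi'+\varphi^3=4z\varphi+2$. So $\tilde F=2/\psi$ satisfies $\tilde F'/\tilde F=\varphi$ and $\tilde F'''=4z\tilde F'+2\tilde F$. The series $F$ is the only solution of this equation in $z^{-1/2}(1+z^{-3}\R[[z^{-3}]])$. Hence $\tilde F=F$.
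\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\Theta=\sum_aT_a\partial/\partial T_a$. It multiplies the coefficient of $T^v$ by $n$. Since $\Theta\kappa=-1$ at $T^*$, it acts on amplitudes as $-\partial/\partial\kappa$.

\emph{Total mass.} By Proposition \ref{pr:exp},
\[
\log\frac{N_{2,0}}{N_{1,0}}=\sum_{d\ge1}\frac1d\sum_v|v|A_v(1)\,T^{dv}.
\]
Near $T^*$ the left side equals $\bi\cdot\ell$. By (\ref{dk}) and Proposition \ref{pr:off}, its image under $\Theta$ is regular, of order $\frac12$ and amplitude $(2V)^{-1/2}$. The series converges in $\mathbb D$, so the terms with $d\ge2$ contribute only $e^{\beta\cdot v/2+o(n)}$ to the coefficient of $T^v$. Lemma \ref{le:tr} gives
\begin{equation}\label{mass}
A_v(1)\sim\frac{n^{-5/2}}{\sqrt{2\pi V}}\,\Omega_v .
\end{equation}
This proves (\ref{growth}).

\emph{Odd moments.} Let $Z_v=X_v+(n-1)/2\ge0$, and define $b_{v,k}$ by
\begin{equation}\label{bdef}
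\sum_k\hbar^{2k}b_{v,k}=\sum_kA_{v,k}[2k-1+n]=A_v(1)\,\frac{\mathbb E\sinh(\hbar Z_v)}{\sinh(\hbar/2)} .
\end{equation}
All $b_{v,k}$ are nonnegative. By Proposition \ref{pr:exp}, the coefficient of $\hbar^{2k}$ in $\log N_1$ is $\sum_dd^{2k-1}\sum_vb_{v,k}T^{dv}$. By Propositions \ref{pr:peak} and \ref{pr:off} and Lemma \ref{le:aibi}, its image under $\Theta$ is regular, of order $3k+1$ and amplitude $4\mathsf c_{2k+1}(V/2)^k$. The terms with $d\ge2$ are negligible as before. Hence
\[
b_{v,k}\sim\frac{4\mathsf c_{2k+1}(V/2)^k}{(3k)!}\,n^{3k-1}\,\Omega_v .
\]
Put $j=2k+1$. By (\ref{bdef}), $A_v(1)\,\mathbb EZ_v^j/j!$ equals $\frac12b_{v,k}$ plus a fixed linear combination of the $b_{v,l}$ with $l<k$. Dividing by (\ref{mass}) and comparing with (\ref{mom}), we obtain
\[
\mathbb EZ_v^j\sim(Vn^3)^{j/2}\,\mathbb E\mathcal A^j\qquad(j\ \text{odd}).
\]

\emph{Identification of the limit.} The nonnegative variables $Z_v/\sqrt{Vn^3}$ have bounded moments of all orders. Any subsequential limit law $\mu$ has the same odd moments as $\mathcal A$. These determine the even moments of the symmetric measure obtained by reflecting $z\,\mu(dz)$ about $0$. By Carleman's criterion, $\mu$ agrees with the law of $\mathcal A$ on $(0,\infty)$. Both are probability measures and $\mathcal A>0$ almost surely, so they coincide.

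All moments converge by uniform integrability. Since $Z_v-X_v=o(n^{3/2})$, the theorem follows.
\end{proof}

\section{Example}\label{sec:ex}

\subsection{Low order terms}

Take $w=1$. For one vertex without loops and $v=2$, the two configurations are nonadmissible. They contribute $\qb{-1}{2}=1$ and $[-1]=-1$, in accordance with Theorem \ref{th:mn}.

For two vertices joined by three arrows, the coefficient of $T_1T_2$ in $N_1$ is $[3]^2=[1]+[3]+[5]$. Proposition \ref{pr:exp} then gives $A_{(1,1)}=1+q+q^2$.

For one vertex with two loops,
\[
N_1=1+[4]\,T+\Bigl(\qb72+[7]\Bigr)T^2+\cdots
=\mathrm{Exp}\bigl([4]\,T+([11]+[7])\,T^2+\cdots\bigr).
\]
This recovers $A_1=q^2$ and $A_2=q^5+q^3$.

\subsection{Numerical check}

For one vertex with $g\ge2$ loops, (\ref{tba}) becomes the Y-system
\[
u_{i+1}u_{i-1}=u_i^2(1-u_i)^{2g-2},\qquad u_0=1,\qquad e^{-\beta}=\lim_{i\to\infty}u_{i+1}/u_i .
\]
The equilibrium is the first critical point of the map $u_1\mapsto e^{-\beta}$. For $g=2$ one finds numerically $u_1\approx0.305$, $e^\beta\approx7.546$ and $V\approx3.85$. The right side of (\ref{growth}) is then about $89$ for $n=5$ and $426$ for $n=6$. The exact values are $A_5(1)=95$ and $A_6(1)=449$. These numbers play no role in the proofs.

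\section{Discussion}\label{sec:dis}

\subsection{Summary}

The Kac polynomials of any quiver are encoded in a Fermionic form with nonnegative terms (Proposition \ref{pr:exp} and Theorem \ref{th:mn}). For a wild quiver its Young diagrams concentrate around the null vector $\rho$ of the difference operator (\ref{diff}). The maximal entropy is the growth rate of $A_v(1)$. The cubic sum (\ref{Vdef}) sets the scale of $X_v$, and the limit law depends neither on the quiver nor on the direction (Theorem \ref{th:main}).

\subsection{Further outlook}

The following problems are not settled here.
\begin{enumerate}
\item[(i)] Treat directions on the walls of $\mathcal C$. These include framed quiver varieties with a fixed framing, for which one component of $\nu$ vanishes.
\item[(ii)] Prove a local limit theorem for the individual coefficients $A_{v,k}$.
\item[(iii)] Determine the limit law for moduli spaces of Higgs bundles of growing rank, which are also considered in \cite{HRV}. Our argument does not apply to them.
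\end{enumerate}

\end{document}
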